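# Multi-Pass Quantum Memory Lower Bounds for Frequency Moments in Insertion-Only Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to polylogarithmic factors, the quantum memory needed to approximate the frequency moment $F_k$, $k>2$, with polylogarithmically many passes over an insertion-only stream. Every $p$-pass quantum algorithm needs $\Omega(n^{1-2/k}/(p^3\log^2 n))$ qubits, so in this regime quantum memory is essentially no better than classical memory. The best published bound we know is $\Omega(n^{1-3/k}/p^3)$, which follows from a result of Jain, Radhakrishnan and Sen and is trivial for $k\le 3$.

We also show why the classical proof cannot be made quantum. Its hard problem, $t$-party promise disjointness, has a one-way quantum protocol with messages of $\tilde O(1+n/t^3)$ qubits, whereas classical messages need $\Omega(n/t^2)$ bits.

Our lower bound separates the occurrences of a planted item by random gaps with a heavy-tailed length distribution. For such instances we prove a quantum cut-and-paste inequality in which the squared errors of the players add up. As a second application, we show that quantum memory does not improve the memory-regret tradeoff for learning with experts, up to polylogarithmic factors.

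## 1 Introduction

A stream of items from $[n]$ defines a frequency vector $f$, and its $k$-th moment is $F_k=\sum_a f_a^k$. Approximating $F_k$ in small space has been a central streaming problem since the work of Alon, Matias and Szegedy [AMS99]. For $k>2$ the classical answer is known. One pass and $\tilde O(n^{1-2/k})$ bits suffice [IW05], and $p$ passes require $\Omega(n^{1-2/k}/p)$ bits, even without deletions [BJKS04, CKS03, Gro09, Jay09].

Quantum memory can save an exponential amount of space on natural streaming problems [KPV24], and it does help with frequency moments when many passes are allowed. Montanaro [Mon16] gave multi-pass speedups for $F_0$, $F_2$ and $F_\infty$. For $k\ge3$, Hamoudi and Magniez [HM19] achieved $p^2s=\tilde O(n^{1-2/k})$ with $s$ qubits. Their saving is polynomial only when the number of passes is polynomial. This leaves the following question.

**Problem 1.1.** Can a quantum algorithm with few passes approximate $F_k$, for some $k>2$, using polynomially less than $n^{1-2/k}$ memory?

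Jain, Radhakrishnan and Sen [JRS03] give a lower bound of $\Omega(n/q^2)$ qubits for $q$-message protocols solving $t$-party promise disjointness. The reduction of [AMS99] has $t=\Theta(n^{1/k})$ and $q\le pt$, and therefore yields $s=\Omega(n^{1-3/k}/p^3)$. This does not exclude, for instance, a two-pass algorithm for $F_3$ with polylogarithmic memory.

We answer Problem 1.1 in the negative. The proof uses only insertions.

### 1.1 Our general framework

We work with a detection problem in which one column of a random matrix is altered on some of its rows. It is the planted structure problem of Garg, Hastings, Pabbaraju and Sharan [GHPS26], with a different distribution on the altered rows.

**Problem 1.2 (Planted column with random gaps; informal).** A matrix has $T=\Theta(m\log m)$ rows and $d$ columns, and its rows arrive in order. Distinguish the following cases.

1. *Null.* All entries are drawn independently from $\mu_0$.
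2. *Planted.* A column $j$ and a parameter $\theta$ are chosen at random. In about $m$ rows, the entry in column $j$ is drawn from $\mu_\theta$ instead. The distance between consecutive planted rows is $2^r$ with probability about $2^{-r}$, for $0\le r\le\log m$.

**Theorem 1.3 (Informal version of Theorem 4.2).** *If $\mathbb E_\theta\,\mu_\theta\le c\mu_0$, then every $p$-pass quantum algorithm for Problem 1.2 uses $\Omega\big(d/(c\,p^3m\log m)\big)$ qubits.*

The domination hypothesis is the one used in [GHPS26]. For constant $p$, the conclusion is within an $O(\log^2m)$ factor of their classical bound for uniformly random rows.

### 1.2 Application to frequency moments

**Theorem 1.4 (Informal version of Theorem 5.1).** *For fixed $k>2$, every $p$-pass quantum algorithm that approximates $\|f\|_k=F_k^{1/k}$ within a factor $\alpha\ge 2$ on insertion-only streams uses*
$$\Omega\!\left(\frac{n^{1-2/k}}{\alpha^2p^3\log^2n}\right)\ \text{qubits.}$$

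For constant $\alpha$, this matches [IW05] up to polylogarithmic factors when $p=\operatorname{polylog}n$, and up to $n^{o(1)}$ when $p=n^{o(1)}$. It also shows that polylogarithmic memory forces polynomially many passes, for every $k>2$.

We do not obtain the exact dependence on $p$. A factor of $p$ remains between our bound and the algorithm of [HM19].

### 1.3 Application to learning with experts

With $d$ experts, $H$ days and $s$ bits of memory, the optimal regret against an oblivious adversary is $\tilde\Theta(\sqrt{Hd/s})$ [SWXZ22, PR23]. The same holds with qubits.

**Theorem 1.5 (Informal version of Theorem 6.1).** *A learner with $s$ qubits of memory has regret $\Omega(\sqrt{Hd/s}/\log d)$ against an oblivious adversary.*

### 1.4 Promise disjointness is easier for quantum players

In promise disjointness, $t$ players hold subsets of $[n]$. Either the sets are pairwise disjoint, or they share one element and are otherwise disjoint. Classical protocols need $\Omega(n/t)$ bits in total [Gro09, Jay09]. One might hope to prove Theorem 1.4 by extending that bound to quantum protocols, but the extension is false.

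**Theorem 1.6 (Informal version of Theorem 7.1).** *Promise disjointness has a one-way quantum protocol with total communication $\tilde O(n/t^2+t)$.*

Hence the one-way bound $\Omega(n/t^2)$ of [JRS03] is tight up to logarithmic factors for $t\le n^{1/3}$. The reduction from promise disjointness cannot give an exponent above $1-3/k$.

### 1.5 Other Related Work

The closest earlier lower bound is [JRS03]. We use its method of purifying the inputs and changing them by local unitaries, which Nayak and Touchette [NT17] developed into a quantum cut-and-paste lemma. For two players, the dependence on the number of rounds was improved in [BGKMT18] and made optimal in [YZ26]. Our new step concerns the dependence on the number of players.

Classically, that dependence is handled by Jayram's inequality for Hellinger distance [Jay09], which underlies the distributed data processing inequalities of [BGMNW16, GHPS26]. Like those works, we measure information only under the null distribution. Our bound on how information decays along the stream is a quantum counterpart of the multi-pass information bound of [BGLWWZ24]. Instances in which only some players hold the heavy item appear in [KPW21], and instances with many scales appear in [BZ25].

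The idea that randomness in a channel can cancel first-order error terms comes from noisy quantum metrology [FI08, DKG12]; see also [RS08]. The protocol of Theorem 1.6 accumulates small rotations, as in interaction-free measurement [KWHZK95]. Recent quantum advantages on random streams appear in [BDJ26, Vor26].

## 2 Technical Overview

Give each row to a player, and let the memory travel through the players $p$ times. Write $\varepsilon=cps/d$. Under the null distribution, the other players learn about $ps/d$ bits about a typical entry of a given player.

By Uhlmann's theorem, a player can therefore imitate the planting of one entry by a local unitary, with an error vector of norm about $\sqrt\varepsilon$. The triangle inequality over $m$ planted players gives error $m\sqrt\varepsilon$ per pass. We need about $\sqrt{m\varepsilon}$. Theorem 1.6 shows that the errors really can align, so the instance must prevent it.

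### 2.1 Information decays across a gap

Suppose a planted player is followed by $2^r-1$ unplanted players. Then the imitating unitary may act on this entire window. Information leaves the window only through its last player, and all rows in the window compete for the same $s$ qubits. On average, the squared error drops to $\varepsilon/2^r$.

### 2.2 Cancelling the errors on average

Let $V^r$ be the best unitary for a window of length $2^r$. When this length occurs, we overcorrect and use
$$L^r=V^r+\lambda_r(V^r-V^{r-1}),\qquad \lambda_r\approx2^r.$$
The coefficients are chosen so that the expectation of $L^r$ telescopes to the best unitary for the longest window, whose error is tiny. Thus each player's error has mean almost zero, and squared errors add.

Overcorrecting at scale $r$ happens with probability $2^{-r}$ and has squared error $4^r\cdot\varepsilon/2^r$. Each scale therefore costs only $\varepsilon$. The average gap has length $O(\log m)$, so the stream grows by only a logarithmic factor.

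### 2.3 Keeping the operators bounded

The operator $L^r$ can have large norm, and a product of $m$ such operators is useless. However, $L^r$ never shrinks a vector, so $W^r=((L^r)^\dagger)^{-1}$ is a contraction. We use $W^r$ instead. The difference between $W^r$ and $L^r$ is controlled by the norm that $(W^r)^\dagger$ removes from the current vector, and these losses telescope along a pass.

### 2.4 Organization of the paper

Section 3 fixes the model. Section 4 proves the general lower bound. Sections 5 and 6 apply it to frequency moments and to experts. Section 7 gives the disjointness protocol. Appendix A contains two deferred calculations.

## 3 Preliminaries

Logarithms are base 2, intervals are sets of integers, and Hilbert spaces are finite-dimensional. A *contraction* is an operator of norm at most 1.

**Basics of quantum information.** We write $S$ for entropy, $\mathrm I$ for mutual information, $D$ for relative entropy, and $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$. We use data processing, strong subadditivity, and the following standard facts; see [Wil17].

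- **(F1)** If unit vectors $\phi,\psi$ on $AC$ have marginals $\rho,\sigma$ on $C$, then the minimum of $\|V\psi-\phi\|^2$ over unitaries $V$ on $A$ is $2-2F(\rho,\sigma)$. Moreover, $2-2F(\rho,\sigma)\le-2\log F(\rho,\sigma)\le D(\rho\|\sigma)$.
- **(F2)** For a state $\sum_x\mu(x)|x\rangle\langle x|_Y\otimes\rho^x_C$ with marginal $\sigma$ on $C$, we have $\mathrm I(Y;C)=\sum_x\mu(x)D(\rho^x\|\sigma)$. Relative entropy is convex in its first argument.
- **(F3)** For independent classical $Y_1,\dots,Y_d$, we have $\sum_j\mathrm I(Y_j;C)\le\mathrm I(Y_1\cdots Y_d;C)$.
- **(F4)** If $M$ has $s$ qubits, then $|S(M|C)|\le s$.

**Multi-pass streaming algorithms.** An algorithm has $s\ge1$ qubits of memory and reads the same stream $p$ times. On each item it applies an arbitrary channel, which may depend on the item, its position and the pass. It measures the memory at the end. It may also use a free read-only random string.

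**Ring protocols.** Player $i\in[T]$ has an input register $X_i$ and a private workspace $G_i$ of any size. The workspaces and an $s$-qubit message $M$ start in an arbitrary pure state $\omega$, independent of the inputs. In each of $p$ passes, players $1,\dots,T$ act in this order. Player $i$ applies a unitary to $MG_i$, controlled on the value of $X_i$. At the end, a measurement $\{E,\mathbb 1-E\}$ on $M$ accepts or rejects.

A streaming algorithm yields a ring protocol: each player dilates the channels for its part of the stream and keeps the environment in its workspace. Our bounds hold for each value of the random string, and hence on average.

## 4 General Lower Bound for Planted Columns

Let $\mu_0$ and $\{\mu_\theta\}$ be distributions on a finite alphabet, where $\theta$ is a random parameter with finite support. Let $m=2^R$ with $R\ge1$, and put $T=20m(R+2)$. Define a distribution on levels $r\in\{0,\dots,R\}$ by
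$$w_r=2^{-r-1}\quad(r<R),\qquad w_R=2^{-R}.$$

Choose $i_1$ uniformly in $[T/2]$ and independent levels $r_1,\dots,r_m\sim w$. Set
$$i_{a+1}=i_a+2^{r_a},\qquad B=\{i_1,\dots,i_m\}\cap[T].$$
Since $\mathbb E\,2^r=R/2+1$, Markov's inequality gives the first bound below. The second holds because $i_a-i_1$ is independent of $i_1$.
$$\Pr[|B|<m]\le\tfrac1{20},\qquad \Pr[i_a=i]\le\tfrac2T\quad\text{for all }a,i.\tag{1}$$

**Problem 4.1.** Player $i$ receives row $i$ of a $T\times d$ matrix.

1. Under $\mathcal D_0$, the entries are independent with law $\mu_0$.
2. Under $\mathcal D_1$, draw a uniform $j\in[d]$, the parameter $\theta$ and the set $B$, independently. Given these, the entries are independent. Entry $(i,j)$ has law $\mu_\theta$ for $i\in B$, and all other entries have law $\mu_0$.

**Theorem 4.2.** *Suppose $\mathbb E_\theta\,\mu_\theta\le c\mu_0$ pointwise. Every $p$-pass ring protocol with an $s$-qubit message satisfies*
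$$\Big|\Pr_{\mathcal D_1}[\mathrm{accept}]-\Pr_{\mathcal D_0}[\mathrm{accept}]\Big|\le116\sqrt{\frac{c\,p^3s\,m(R+1)}{d}}.$$

We first introduce the quantities used in the proof. Give player $i$ a copy $Y_i=(Y_{i1},\dots,Y_{id})$ of its input, which the protocol never touches. Let $A_i=X_iY_iG_i$, and let $A_J$ consist of the registers $A_i$ with $i\in J\cap[T]$. The null input is represented by
$$\psi=\omega\otimes\bigotimes_{i,j}\sum_x\sqrt{\mu_0(x)}\,|x\rangle_{X_{ij}}|x\rangle_{Y_{ij}}.$$

Fix $j$ and $\theta$. Let $Z_i$ be a unitary on $X_{ij}Y_{ij}$ that replaces $\mu_0$ by $\mu_\theta$ in this factor, and let $Z_i=\mathbb 1$ for $i>T$. Put
$$\phi_i=Z_i\psi,\qquad\phi_B=\prod_{i\in B}Z_i\,\psi.$$
The vector $\phi_B$ represents the planted input given $(j,\theta,B)$.

We keep these vectors fixed and let the operators evolve. Let $U_\ell$ be the unitary of the first $\ell$ passes, with $U_0=\mathbb 1$, and define the algebra
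$$\mathcal A_\ell(J)=\{U_\ell^\dagger NU_\ell:\ N\text{ is an operator on }A_J\}.$$
The cost of imitating one planted entry within a window is
$$\delta_\ell(i,r)=\min\big\{\|V\psi-\phi_i\|^2:\ V\in\mathcal A_\ell([i,i+2^r))\text{ unitary}\big\}.$$
It is nonincreasing in $r$, and it vanishes if $\ell=0$ or $i>T$. Finally, put
$$\Delta_\ell(i)=\sum_{r=0}^R2^r\delta_\ell(i,r),\qquad\Gamma_\ell=\mathbb E\sum_{a=1}^m\Delta_\ell(i_a),$$
where the expectation is over $i_1,r_1,\dots,r_m$. All these quantities depend on $(j,\theta)$.

Theorem 4.2 follows from two statements.

**Lemma 4.3 (Information across a gap).** *For every $\ell\le p$ and $r\le R$,*
$$\sum_{i=1}^T\mathbb E_{j,\theta}\,\delta_\ell(i,r)\le\frac{2cps}{d}\cdot\frac{T}{2^r}.$$

**Theorem 4.4 (Cut-and-paste with random gaps).** *Let $\operatorname{acc}(\chi)$ be the acceptance probability from the initial vector $\chi$. For every fixed $(j,\theta)$,*
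$$\mathbb E_B\,|\operatorname{acc}(\phi_B)-\operatorname{acc}(\psi)|\le2\sum_{\ell=1}^p\sqrt{420(\Gamma_\ell+\Gamma_{\ell-1})}.$$

### 4.1 Proof of Theorem 4.2

By (1) and Lemma 4.3,
$$\mathbb E_{j,\theta}\,\Gamma_\ell\le\frac{2m}T\sum_{i=1}^T\mathbb E_{j,\theta}\,\Delta_\ell(i)\le\frac{4cps\,m(R+1)}d.$$
Average Theorem 4.4 over $(j,\theta)$ and apply Jensen's inequality. The advantage is at most $2p\sqrt{3360\,cps\,m(R+1)/d}$, and $2\sqrt{3360}<116$. ∎

### 4.2 Proof of Lemma 4.3

All entropies refer to the run on $\psi$. Fix an interval $[g,h]\subseteq[T]$. For $g\le i\le h+1$, let $C_i=A_{[T]\setminus[i,h]}$. We claim that at the end of pass $\ell$,
$$\sum_{i=g}^h\mathrm I(Y_i;MC_i)\le2\ell s.\tag{2}$$

Initially every term is zero. Follow the term for $i$ through one pass.

- Players outside $[i,h]$ apply unitaries to $MC_i$, so their steps do not change it.
- Just before player $i$ acts, we have $\mathrm I(Y_i;C_i)\le\mathrm I(Y_i;MC_i)$.
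- Players in $[i,h]$ do not touch $Y_iC_i$, so their steps do not change $\mathrm I(Y_i;C_i)$.

Thus the term grows during the pass by at most $\mathrm I(Y_i;M|C_i)$, evaluated just after player $h$ acts. This moment is the same for every $i$. Since $C_{i+1}=C_iA_i$, strong subadditivity gives
$$\mathrm I(Y_i;M|C_i)\le\mathrm I(A_i;M|C_i)=S(M|C_i)-S(M|C_{i+1}).$$
The sum over $i$ telescopes to at most $2s$, by (F4). This proves (2).

Now partition $[T]$ into $T/2^r$ intervals of length $2^r$. Let $[g,h]$ be the one containing $i$, so that $[i,h]\subseteq[i,i+2^r)$. After pass $\ell$, let $\rho^x$ be the state of $MC_i$ given $Y_{ij}=x$.

The register $X_{ij}$ keeps its value and is traced out. Hence the marginals of $U_\ell\psi$ and $U_\ell\phi_i$ on $MC_i$ are $\sigma=\sum_x\mu_0(x)\rho^x$ and $\sum_x\mu_\theta(x)\rho^x$. By (F1), (F2) and the domination hypothesis,
$$\mathbb E_\theta\,\delta_\ell(i,r)\le\mathbb E_\theta\sum_x\mu_\theta(x)D(\rho^x\|\sigma)\le c\,\mathrm I(Y_{ij};MC_i).$$
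By (F3), the average over $j$ is at most $(c/d)\,\mathrm I(Y_i;MC_i)$. Summing (2) over the intervals proves the lemma. ∎

### 4.3 A quantum cut-and-paste inequality

We now prove Theorem 4.4. For a fixed $\ell$, the algebras of disjoint intervals commute. We also need one relation between consecutive passes.

**Claim 4.5.** *For $\ell\ge1$ and every $i$, the algebra $\mathcal A_\ell([1,i))$ commutes with $\mathcal A_{\ell-1}([i,\infty))$.*

*Proof.* Let $U$ be the unitary of the protocol up to the moment in pass $\ell$ at which exactly the players before $i$ have acted. The rest of that pass does not touch $A_{[1,i)}$. The part already performed does not touch $A_{[i,\infty)}$. So both algebras are conjugates, by the same $U$, of operators on disjoint registers. ∎

The next lemma turns an extrapolation of two unitaries into a contraction. Its proof is in Appendix A.

**Lemma 4.6.** *Let $V,\tilde V$ be unitaries, let $\lambda\ge0$, and let $L=(1+\lambda)V-\lambda\tilde V$. Then $L$ is invertible and $W=(L^\dagger)^{-1}$ is a contraction. Put $\kappa=\lambda(1+\lambda)\|(V-\tilde V)\psi\|^2$. Then $\|(L-W)\psi\|^2\le\kappa$, and for every vector $y$,*
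$$|\langle(L-W)\psi,y\rangle|^2\le\kappa\big(\|y\|^2-\|W^\dagger y\|^2\big).$$

**The local operators.** Choose a unitary $V_\ell^{i,r}$ attaining $\delta_\ell(i,r)$, with $V_0^{i,r}=Z_i$. Let $P_r=w_0+\dots+w_r$, $P_{-1}=0$ and $\lambda_r=P_{r-1}/w_r$. Define
$$L_\ell^{i,r}=(1+\lambda_r)V_\ell^{i,r}-\lambda_rV_\ell^{i,r-1},\qquad W_\ell^{i,r}=\big((L_\ell^{i,r})^\dagger\big)^{-1}.$$
Here $\lambda_0=0$, so the second term is absent for $r=0$. Let $\kappa_\ell^{i,r}$ be the corresponding number from Lemma 4.6.

The contraction $W_\ell^{i,r}$ belongs to $\mathcal A_\ell([i,i+2^r))$, and $W_0^{i,r}=Z_i$. Since $w_rL_\ell^{i,r}=P_rV_\ell^{i,r}-P_{r-1}V_\ell^{i,r-1}$, we have the cancellation
$$\mathbb E_{r\sim w}\,L_\ell^{i,r}=V_\ell^{i,R}.\tag{3}$$

**Claim 4.7.** *Fix $\ell$ and $i$, and omit them from the notation. Then*
$$\mathbb E_r\,\kappa^r\le16\Delta,\qquad\mathbb E_r\|L^r\psi-\phi\|^2\le17\Delta,\qquad\mathbb E_r\|W^r\psi-\phi\|^2\le66\Delta,\qquad\|V^R\psi-\phi\|^2\le\Delta/m.$$

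This calculation is also in Appendix A. Now define
$$\Omega_\ell=\prod_{a=1}^mW_\ell^{i_a,r_a}.$$
The factors belong to the disjoint windows $[i_a,i_{a+1})$, so they commute. Each $\Omega_\ell$ is a contraction, and $\Omega_0\psi=\phi_B$. The main step is to show that $\Omega_\ell\psi$ moves little in one pass.

**Lemma 4.8.** *For $1\le\ell\le p$, we have $\mathbb E\|\Omega_\ell\psi-\Omega_{\ell-1}\psi\|^2\le420(\Gamma_\ell+\Gamma_{\ell-1})$.*

*Proof.* Let $K_a=(W_\ell^{i_a,r_a})^\dagger W_{\ell-1}^{i_a,r_a}$. By Claim 4.5, $W_{\ell-1}^{i_a,r_a}$ commutes with $(W_\ell^{i_{a'},r_{a'}})^\dagger$ whenever $a'<a$. Therefore
$$\Omega_\ell^\dagger\Omega_{\ell-1}=K_m\cdots K_1.$$
Set $v_0=\psi$, $v_a=K_av_{a-1}$ and $\eta_a=\mathbb E[1-\operatorname{Re}\langle\psi,v_a\rangle]$. Since $\|v_a\|\le1$, both terms on the left of the identity
$$\mathbb E\|v_a-\psi\|^2+\mathbb E\big[1-\|v_a\|^2\big]=2\eta_a\tag{4}$$
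are nonnegative. Also $\mathbb E\|\Omega_\ell\psi-\Omega_{\ell-1}\psi\|^2\le2\eta_m$. It remains to bound $\eta_m$.

*One step.* Condition on $i_1,r_1,\dots,r_{a-1}$. This fixes $i=i_a$, the contraction $O=K_{a-1}\cdots K_1$, and $v=v_{a-1}=O\psi$. The level $r=r_a$ still has law $w$. By Claim 4.5 and commutation at equal times, $O$ commutes with $\mathcal A_{\ell-1}([i,\infty))$.

Write $L,W,\kappa$ for the objects with indices $(\ell,i,r)$, and $L',W'$ for those with indices $(\ell-1,i,r)$. Put
$$\bar\Delta=\Delta_\ell(i)+\Delta_{\ell-1}(i),\qquad y=W'v,\qquad\beta=(L'-L)\psi.$$
Then $v_a=W^\dagger y$ and $v=(L')^\dagger y$. Consequently,
$$\langle\psi,v\rangle-\langle\psi,v_a\rangle=\langle(L-W)\psi,y\rangle+\langle\beta,y\rangle.\tag{5}$$

For the first term, use Lemma 4.6 and $\|y\|\le\|v\|$:
$$|\langle(L-W)\psi,y\rangle|\le\sqrt{\kappa(\|v\|^2-\|v_a\|^2)}\le2\kappa+\tfrac18\big(\|v\|^2-\|v_a\|^2\big).\tag{6}$$
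By Claim 4.7, $2\,\mathbb E_r\kappa\le32\bar\Delta$.

For the second term, let $u=V_\ell^{i,R}\psi$ and $u'=V_{\ell-1}^{i,R}\psi$. These unit vectors do not depend on $r$. By (3), $\mathbb E_r\beta=u'-u$. Since $O$ commutes with both $W'$ and $V_{\ell-1}^{i,R}$,
$$y=OW'\psi=O(W'\psi-u')+u'+V_{\ell-1}^{i,R}(v-\psi).$$
Only the first summand depends on $r$. Using $\operatorname{Re}\langle u'-u,u'\rangle=\frac12\|u'-u\|^2$, we get
$$\mathbb E_r\operatorname{Re}\langle\beta,y\rangle\le\mathbb E_r\big[\|\beta\|\,\|W'\psi-u'\|\big]+\tfrac12\|u'-u\|^2+\|u'-u\|\,\|v-\psi\|.\tag{7}$$

Comparing each vector with $\phi_i$ and applying Claim 4.7 gives
$$\mathbb E_r\|\beta\|^2\le34\bar\Delta,\qquad\mathbb E_r\|W'\psi-u'\|^2\le134\bar\Delta,\qquad\|u'-u\|^2\le2\bar\Delta/m.$$
By Cauchy–Schwarz, the first term in (7) is at most $68\bar\Delta$. The second is at most $\bar\Delta$. The third is at most
$$2m\|u'-u\|^2+\frac{\|v-\psi\|^2}{8m}\le4\bar\Delta+\frac{\|v-\psi\|^2}{8m}.$$
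Combining (5)–(7) and removing the conditioning,
$$\eta_a-\eta_{a-1}\le105\,\mathbb E\big[\Delta_\ell(i_a)+\Delta_{\ell-1}(i_a)\big]+\tfrac18\mathbb E\big[\|v_{a-1}\|^2-\|v_a\|^2\big]+\tfrac1{8m}\mathbb E\|v_{a-1}-\psi\|^2.$$

*Summing the steps.* Let $\eta^*=\max_{a\le m}\eta_a$. Sum the last inequality over the first $a$ steps, starting from $\eta_0=0$. The middle terms telescope. By (4), they contribute at most $\eta^*/4$, and so do the last terms. Hence
$$\eta^*\le105(\Gamma_\ell+\Gamma_{\ell-1})+\eta^*/2,$$
which gives $\eta_m\le210(\Gamma_\ell+\Gamma_{\ell-1})$. ∎

*Proof of Theorem 4.4.* Let $\xi=\|\Omega_p\psi-\phi_B\|$. Since $\phi_B=\Omega_0\psi$, Lemma 4.8 and the triangle inequality give
$$\mathbb E\,\xi\le\sum_{\ell=1}^p\sqrt{420(\Gamma_\ell+\Gamma_{\ell-1})}.$$
Let $Q=U_p^\dagger\sqrt E\,U_p$, so that $\operatorname{acc}(\chi)=\|Q\chi\|^2$. As $E$ acts only on $M$, the contraction $Q$ commutes with $\Omega_p$. Thus
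$$\|Q\phi_B\|\le\|\Omega_pQ\psi\|+\xi\le\|Q\psi\|+\xi.$$
Both $\|Q\phi_B\|$ and $\|Q\psi\|$ are at most 1, so $\operatorname{acc}(\phi_B)-\operatorname{acc}(\psi)\le2\xi$. The same argument with $\mathbb 1-E$ bounds the opposite difference. ∎

## 5 Multi-Pass Lower Bound for Frequency Moments

**Theorem 5.1.** *Let $k>2$ and $\alpha\ge2$. Consider a $p$-pass quantum algorithm with $s$ qubits. Suppose that on every insertion-only stream of at most $n$ items from $[n]$, it outputs a number in $[\|f\|_k,\alpha\|f\|_k]$ with probability at least $2/3$. Then*
$$s=\Omega\!\left(\frac{n^{1-2/k}}{k^2\alpha^2p^3\log^2n}\right),$$
*with an absolute implied constant.*

*Proof.* Let $m=2^R$ be the least power of two greater than $11k\alpha n^{1/k}$. If $m>\sqrt n$, the bound is trivial. Otherwise, for large $n$, we have $T=20m(R+2)\le n$. Put $d=\lfloor n/T\rfloor\ge n/(2T)$.

Use the alphabet $[T]$. Let $\mu_0$ be uniform, let $\theta$ be uniform in $[T]$, and let $\mu_\theta$ be the point mass at $\theta$. Then $\mathbb E_\theta\mu_\theta=\mu_0$, so $c=1$. Identify $[d]\times[T]$ with a subset of $[n]$. Player $i$ inserts the items $(j,X_{ij})$ for $j=1,\dots,d$. The stream has length $Td\le n$. The protocol accepts if the estimate is at least $m$.

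Under $\mathcal D_0$, each frequency $f_a$ in $[d]\times[T]$ has law $\mathrm{Bin}(T,1/T)$. Hence
$$\mathbb E f_a^k\le k^k\,\mathbb E e^{f_a}\le k^ke^{e-1}\le6k^k.$$
By Markov's inequality, with probability at least $19/20$,
$$\|f\|_k\le k(120n)^{1/k}\le11kn^{1/k}<m/\alpha.$$
The protocol therefore accepts with probability at most $1/3+1/20$.

Under $\mathcal D_1$, the item $(j,\theta)$ occurs at least $|B|$ times. By (1), the protocol accepts with probability at least $2/3-1/20$.

The advantage exceeds $1/5$. Theorem 4.2 gives
$$s=\Omega\!\left(\frac d{p^3m\log m}\right)=\Omega\!\left(\frac n{p^3m^2\log^2n}\right).$$
Substituting $m\le22k\alpha n^{1/k}$ completes the proof. ∎

## 6 Memory-Regret Tradeoffs for Quantum Learners

On each of $H$ days, a learner measures its memory to choose one of $d$ experts. It then sees a loss vector in $\{0,1\}^d$ and updates its memory by a channel. Its regret is its total loss minus that of the best expert.

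**Theorem 6.1.** *There is an absolute constant $C$ for which the following holds. Let $\log(H+1)\le s\le d/C$ and $H\ge d/s$. If a learner with $s$ qubits has regret at most $\rho$ with probability at least $2/3$ on every fixed loss sequence, then $\rho=\Omega(\sqrt{Hd/s}/\log d)$.*

*Proof.* Choose the largest $m=2^R$ with $116\sqrt{4sm(R+1)/d}\le1/10$. Then $T=\Theta(d/s)$ and $T\le d/s\le H$. By taking $C$ large, we may assume that $m$ is large.

Each row describes $b=\lfloor H/T\rfloor$ consecutive days, and each column describes one expert. All losses after day $Tb$ are zero. Let $\mu_0$ be uniform on $\{0,1\}^b$. The single planted distribution $\mu_1$ is $\mu_0$ conditioned on Hamming weight $|x|\le b/2$. Thus $c=2$. The mean weight under $\mu_1$ is $b/2-\gamma$, where Khintchine's inequality gives
$$\gamma\ge\tfrac12\,\mathbb E_{\mu_0}\big||x|-b/2\big|\ge\sqrt b/6.$$

Suppose $\rho\le m\gamma/4$. Run the learner together with a counter for its loss, using at most $2s$ qubits. Accept if the total loss is at most $Tb/2-m\gamma/2$.

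Under $\mathcal D_0$, the learner's loss is a sum of $Tb$ fair bits. By Chebyshev's inequality, the acceptance probability is at most $36T/m^2\le1/50$.

Under $\mathcal D_1$, condition on $j$ and on a set $B$ of size $m$. The loss of expert $j$ has mean $Tb/2-m\gamma$ and variance at most $Tb/2$. It exceeds its mean by $m\gamma/4$ with probability at most $288T/m^2\le1/50$. By (1), the acceptance probability is at least $2/3-1/20-1/50$.

This contradicts Theorem 4.2 with $p=1$, which bounds the advantage by $1/10$. Hence
$$\rho>m\gamma/4=\Omega\big(m\sqrt{H/T}\big)=\Omega\big(\sqrt{Hd/s}/\log d\big).\qquad∎$$

## 7 A Quantum Protocol for Promise Disjointness

**Theorem 7.1.** *For $2\le t\le n$, promise disjointness has a one-way quantum protocol with error at most $1/10$ in which each of the $t-1$ messages has $O((n/t^3+\log t)\log n)$ qubits. The protocol needs no shared randomness or entanglement.*

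*Proof.* Let the sets be $X_1,\dots,X_t$. Call player $i$ *light* if $|X_i|\le2n/t+1$. The promise implies $\sum_i\max(|X_i|-1,0)\le n$, so fewer than $t/2$ players are not light. Thus at least $q=\lfloor t/2\rfloor$ of the first $t-1$ players are light. Call the first $q$ of these *active*. A counter in the message lets each player tell whether it is active.

We first describe an uncompressed protocol. The message has one qubit for each element of $[n]$, initially $|0\rangle$. Let $\vartheta=\pi/(2q)$.

1. An active player $i$ resets every qubit outside $X_i$ to $|0\rangle$, and rotates every qubit in $X_i$ by the angle $\vartheta$ towards $|1\rangle$.
2. Every other player before the last forwards the message unchanged.
3. Player $t$ measures all qubits, and reports an intersection if some qubit in $X_t$ is 1.

After an active player $i$ acts, the state is a product state. Qubits outside $X_i$ are $|0\rangle$. Each element of $X_i$ other than the common element was absent from the previous active set, so its qubit is $\cos\vartheta|0\rangle+\sin\vartheta|1\rangle$.

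A common element is never reset and is rotated $q$ times, so its qubit ends in $|1\rangle$. If the sets are disjoint, every qubit in $X_t$ stays $|0\rangle$. The uncompressed protocol is therefore always correct.

Apart from the common element, the Hamming weight of each message is binomial with mean at most
$$\nu=(2n/t+1)\vartheta^2=O(n/t^3+1).$$
Let $z=\lceil6\nu+2\log(10t)\rceil$. By the Chernoff bound, the total weight exceeds $z$ with probability at most $2^{-z}\le1/(100t^2)$.

Each active player now also measures whether the weight is at most $z$, and replaces the state by $|0^n\rangle$ if it is not. Applied to the uncompressed state, this operation changes it by at most $\sqrt2/(10t)$ in trace distance. Channels do not increase trace distance, so the total error is at most $q\sqrt2/(10t)<1/10$.

Every message now lies in a fixed subspace of dimension at most $(n+1)^z$. Together with the counter, it fits in $O(z\log n)$ qubits. ∎

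## Appendix A Proofs from Section 4

**Proof of Lemma 4.6.** Expanding the product gives
$$L^\dagger L=\mathbb 1+\lambda(1+\lambda)(V-\tilde V)^\dagger(V-\tilde V)\succeq\mathbb 1.$$
Thus $L$ is invertible, $W^\dagger=L^{-1}$ is a contraction, and $\|L\psi\|^2=1+\kappa$.

Let $N=\mathbb 1-WW^\dagger$, so that $0\preceq N\preceq\mathbb 1$. Since $W^\dagger L=\mathbb 1$,
$$NL=L-W,\qquad\langle L\psi,NL\psi\rangle=\|L\psi\|^2-1=\kappa.$$
The first bound follows from $N^2\preceq N$. The second is the Cauchy–Schwarz inequality for the positive form defined by $N$:
$$|\langle NL\psi,y\rangle|^2\le\kappa\,\langle y,Ny\rangle=\kappa\big(\|y\|^2-\|W^\dagger y\|^2\big).\qquad∎$$

**Proof of Claim 4.7.** Write $\delta_r=\|V^r\psi-\phi\|^2$. For $r\ge1$, we have $\delta_r\le\delta_{r-1}$ and $\lambda_r\le1+\lambda_r\le1/w_r\le2^{r+1}$. By the triangle inequality, both $\kappa^r$ and $\|L^r\psi-\phi\|^2$ are at most $4\delta_{r-1}/w_r^2$. After multiplication by $w_r$, both are at most $16\cdot2^{r-1}\delta_{r-1}$.

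For $r=0$, we have $\kappa^0=0$ and $\|L^0\psi-\phi\|^2=\delta_0\le\Delta$. Summing over $r$ gives the first two bounds. By Lemma 4.6,
$$\|W^r\psi-\phi\|^2\le2\kappa^r+2\|L^r\psi-\phi\|^2,$$
which gives the third. The fourth holds because $m\delta_R$ is one of the terms of $\Delta$. ∎
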